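\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\mathsf{poly}}
\newcommand{\mc}{\mathsf{mincut}}
\newcommand{\cyc}{\mathsf{cyc}}
\newcommand{\ball}{\mathsf{Ball}}
\newcommand{\mincr}{\mathsf{mincr}}
\newcommand{\E}{\mathbb{E}}

\title{Cut- and Flow-Preserving Vertex Sparsifiers\\ for Planar and Minor-Free Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A vertex sparsifier replaces a capacitated graph with $k$ terminals by a small graph that has nearly the same terminal cuts or, more strongly, nearly the same multicommodity flows. Chen and Tan proved that planar graphs have planar quality-$(1+\eps)$ cut sparsifiers on $k\cdot\poly(\log k/\eps)$ vertices.

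Our first result is that $O(k\cdot\poly(1/\eps))$ vertices suffice, which is optimal in $k$. The sparsifier is obtained by contracting edges, and it preserves all multicommodity flows. To our knowledge, no size bound depending only on $k$ and $\eps$ was known for flows in planar graphs. On a surface of Euler genus $g$ the size is $O((k+g)\cdot\poly(1/\eps))$.

Our second result is that, for fixed $h$ and $\eps$, every $K_h$-minor-free graph has a quality-$(1+\eps)$ cut sparsifier on $k\cdot\poly(\log k)$ vertices. The only earlier bound we know for this family is the doubly exponential one for general graphs.
\end{abstract}

\tableofcontents
\newpage

\section{Introduction}

Let $G$ be a graph with edge capacities and a set $T$ of $k$ \emph{terminals}. A graph $H$ containing $T$ is a \emph{cut sparsifier} of \emph{quality} $q$ if it preserves, within a factor $q$, the minimum cut between the two sides of each bipartition of $T$ \cite{HKNR98,Moi09}. It is a \emph{flow sparsifier} if it preserves the congestion needed to route each multicommodity demand between terminals \cite{LM10}. The second requirement implies the first. In both cases one wants $H$ to have few vertices.

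Exact cut sparsifiers on $2^{2^k}$ vertices always exist \cite{HKNR98}. In planar graphs the optimal size is $2^{\Theta(k)}$ \cite{KR13,KPZ19}. Chen and Tan \cite{CT25} showed that allowing quality $1+\eps$ brings the planar bound down to $k\cdot\poly(\log k/\eps)$. Filtser, Goranci, Momeni, Patel and Probst Gutenberg \cite{FGMPP26} recently obtained size $\tilde O(k/\eps^{O(1)})$ in near-linear time. Both constructions use distance emulators of the dual graph, and their output need not be a minor of $G$.

Less is known about flows. Andoni, Gupta and Krauthgamer \cite{AGK14} asked for quality-$(1+\eps)$ flow sparsifiers whose size depends only on $k$ and $\eps$. These exist for quasi-bipartite graphs \cite{AGK14} and for planar graphs with all terminals on one face \cite{AGK14,GHP20}. In general graphs, already with six terminals, they cannot be exact \cite{KM23}, and for small $\eps$ they cannot be obtained by contraction \cite{CT24}. This leaves the following question.
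\begin{center}
\emph{Do planar graphs have sparsifiers of linear size, and do small sparsifiers\\ also exist for flows and for wider families of graphs?}
\end{center}

\subsection{Our Results}

Our main result strengthens Theorem 1 of \cite{CT25}.

\begin{theorem}\label{thm:planar}
There is an absolute constant $c$ such that, for all $k\ge2$, $g\ge0$ and $0<\eps<1$, every connected graph of Euler genus at most $g$ with $k$ terminals has a quality-$(1+\eps)$ flow sparsifier on $O((k+g)/\eps^c)$ vertices that is obtained by contracting edges.
\end{theorem}

For $g=0$ the sparsifier is in particular a planar cut sparsifier. Theorem~\ref{thm:planar} therefore removes all logarithmic factors from the bound of \cite{CT25}, preserves flows as well as cuts, and produces a minor of the input. It also shows that the obstruction to contraction in \cite{CT24} does not occur on any fixed surface. The proof gives $c=200$, which we have not optimized.

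Our second result does not use an embedding.

\begin{theorem}\label{thm:minor}
For all $h\ge3$, $k\ge2$ and $0<\eps<1$, every $K_h$-minor-free graph with $k$ terminals has a quality-$(1+\eps)$ cut sparsifier on
$k\cdot(\log k)^{O(1)}\cdot 2^{2^{O_h(1/\eps^3)}}$
vertices. The exponent of $\log k$ is an absolute constant.
\end{theorem}

Here the dependence on $\eps$ is much worse than in Theorem~\ref{thm:planar}, and the sparsifier need not be minor-free. Both theorems are existence results, and we make no claim about running time. Table~\ref{table} compares them with earlier bounds.

\begin{table}[h]
\centering\small
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|c|c|c|c|c|}
\hline
Family & Preserves & Quality & Size & Output & Source\\ \hline
General & cuts & $1$ & $2^{2^k}$ & unrestricted & \cite{HKNR98}\\ \hline
Planar & cuts & $1$ & $2^{\Theta(k)}$ & minor & \cite{KR13,KPZ19}\\
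Planar, one face & flows & $1$ & $O(k^2)$ & planar & \cite{GHP20}\\
Planar & cuts & $1+\eps$ & $k\cdot\poly(\log k/\eps)$ & planar & \cite{CT25}\\
Planar & flows & $1+\eps$ & $k\cdot\poly(1/\eps)$ & minor & Theorem~\ref{thm:planar}\\ \hline
Euler genus $g$ & flows & $1+\eps$ & $(k+g)\cdot\poly(1/\eps)$ & minor & Theorem~\ref{thm:planar}\\ \hline
$K_h$-minor-free & cuts & $1+\eps$ & $O_{h,\eps}(k\cdot\poly\log k)$ & unrestricted & Theorem~\ref{thm:minor}\\ \hline
\end{tabular}
\caption{Size bounds for sparsifiers of quality $1$ or $1+\eps$.}\label{table}
\end{table}

\subsection{Technical Overview}

\paragraph{Linear size.}
As in \cite{CKT22,CT25,CC25}, we repeatedly divide the graph into pieces and compress each piece. When the graph has $n$ vertices, our pieces have $\poly(n/(k+g))$ boundary vertices, and we allow an error that is a small negative power of $n/(k+g)$. Each round halves $n$, so the errors form a geometric series and no logarithm is lost. For this it is enough to compress a piece with $B$ boundary vertices to about $B^{7/4}$ vertices.

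Contracting edges deletes them from the dual, so we look for a dual subgraph that has few cycles and nearly preserves distances. We start from the shortest paths used in \cite{Tho04,CGH16}, sample a few of them, and reroute most of the others along the sample. The count uses a packing argument in the spirit of Chang and Conroy \cite{CC25}: a short path meets few longer ones. Their bound for distance-approximating minors depends on the ratio between edge lengths, which we cannot afford.

\paragraph{From cuts to flows.}
For a piece in a disc, the Okamura--Seymour theorem turns cut preservation into flow preservation, as observed in \cite{AGK14}. We arrange that every other piece is an annulus. There a theorem of van Hoesel and Schrijver \cite{vHS90} applies, but it requires preserving dual distances for infinitely many winding numbers, rather than the finitely many patterns of \cite{CT25}. In a short annulus we reduce large winding numbers to small ones. In a long annulus we show that the middle can be contracted, because commodities can be rearranged along cycles near the two ends.

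\paragraph{Minor-free graphs.}
Given any edge lengths, we find a balanced cut and a few portals such that routing the cut edges through the portals adds little to the total length. This is related to the stochastic embeddings of \cite{CLPP23}, but our number of portals depends neither on the number of vertices nor on the lengths. The proof builds a clique minor from random flow paths, an idea from \cite{BLR10,KL24} also used in \cite{Le26}. Recursion and the duality between lengths and capacities \cite{Rac08,EGK14} then approximate $G$ by an average of decompositions into parts with few terminals. This already gives size $\tilde O_{h,\eps}(k^2)$. To reach near-linear size, we make all the decompositions share their portals. The shared portals come from a hierarchy of minimum balanced cuts, which are well linked, as in tree cut sparsifiers \cite{RST14}.

\subsection{Related Work}

\paragraph{Constant and polylogarithmic quality.}
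Minor-free graphs have constant-quality flow sparsifiers on the terminals alone \cite{LM10,EGK14}. In general graphs, contraction-based flow sparsifiers of near-linear size can require quality $\Omega((\log k)^{0.3})$ \cite{CTY26}.

\paragraph{Distance sparsifiers.}
Planar graphs have planar $(1+\eps)$-emulators of near-linear size \cite{CKT22}. Distance-approximating minors were constructed in \cite{CGH16,CC25}.

\subsection{Organization}

Section~\ref{sec:prelim} fixes notation. Sections~\ref{sec:planar} and~\ref{sec:minor} prove Theorems~\ref{thm:planar} and~\ref{thm:minor} and are independent of each other. The appendix proves a topological lemma.

\section{Preliminaries}\label{sec:prelim}

Logarithms have base $2$. Graphs are undirected and may have loops and parallel edges. The input $G=(V,E,w)$ is connected and has positive capacities. For Theorem~\ref{thm:minor} this loses nothing, since components can be treated separately. We write $\delta(X)$ for the set of edges with exactly one end in $X$. When edges have lengths, $|W|$ is the length of a walk $W$ and $d(\cdot,\cdot)$ is the distance. We write $\cyc(R)$ for the number of edges of $R$, minus the number of vertices, plus the number of components.

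\paragraph{Cut and flow sparsifiers.}
A graph $H$ with $T\subseteq V(H)$ is a quality-$q$ cut sparsifier if
\[
\mc_G(S,T\setminus S)\le \mc_H(S,T\setminus S)\le q\cdot\mc_G(S,T\setminus S)\qquad\text{for all } S\subseteq T.
\]
This agrees with \cite{CT25} up to scaling $H$. A \emph{flow} is a finite weighted family of walks between terminals. Its \emph{demand} records the total weight between each pair of distinct terminals. Its \emph{load} on an edge is the total weight using that edge, with multiplicity. It has \emph{congestion} $q$ if the load on each edge $e$ is at most $qw_e$.

The graph $H$ is a quality-$q$ flow sparsifier if every demand routable with congestion $1$ in $G$ is so routable in $H$, and every demand routable with congestion $1$ in $H$ is routable with congestion $q$ in $G$. By max-flow min-cut, $H$ is then a quality-$q$ cut sparsifier. Qualities multiply when sparsifiers are composed.

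\paragraph{Good edge sets.}
A set $F$ of edges is \emph{$q$-good} if it contains all edges of capacity $0$ and has the following property: whenever a flow has load at most $w_e$ on every $e\in F$, its demand can be routed with congestion $q$. The \emph{order} of $F$ is the number of components of $G-F$. No such component contains two terminals, so contracting all edges outside $F$ gives a quality-$q$ flow sparsifier whose size is the order of $F$. A $q'$-good set of that sparsifier is a $qq'$-good set of $G$ of the same order.

\begin{observation}\label{obs:glue}
Suppose $G$ arises from disjoint graphs $G_i$ by identifying some of their terminals and deleting edges of capacity $0$, and every terminal of $G$ comes from a terminal of some $G_i$. If $F_i$ is $q$-good in $G_i$ for each $i$, then $E(G)\cap\bigcup_i F_i$ is $q$-good in $G$. Its order is at most the sum of the orders of the $F_i$.
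\end{observation}
\begin{proof}
Split the walks of a flow at the terminals of the $G_i$, reroute within each $G_i$, and concatenate. Identifying vertices cannot increase the number of components.
\end{proof}

\section{Proof of Theorem~\ref{thm:planar}}\label{sec:planar}

Throughout this section $0<\gamma\le1/4$ is an accuracy parameter.

\subsection{Preparation: pieces and their duals}

A \emph{piece} is a connected graph $A$ drawn in a closed disc or a closed annulus so that each boundary circle is a cycle of $A$, possibly a loop. Boundary edges have capacity $0$, and all other edges have positive capacity. The terminals are the boundary vertices, and the \emph{perimeter} is the number of boundary edges. Most of this section is spent on the following lemma.

\begin{lemma}\label{lem:piece}
Every piece of perimeter $B$ has a $(1+O(\gamma))$-good set of order $O(B^{7/4}\gamma^{-12})$.
\end{lemma}

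The \emph{dual} $A^*$ has a node in each face of the piece. It has an edge across each non-boundary edge $e$, of length $w_e$. A node is a \emph{port} if its face is incident to a boundary edge. The ordinary planar dual is obtained from $A^*$ by adding a node for each boundary circle and an edge across each boundary edge.

Let $\Gamma$ be a curve that avoids the vertices of $A$ and has both ends on the boundary. Write $w(\Gamma)$ for the total capacity it crosses, with multiplicity. For a walk $P$, write $\mincr(P,\Gamma)$ for the least number of intersections between curves homotopic to $P$ and to $\Gamma$. Homotopies fix endpoints and stay in the disc or annulus.

\begin{theorem}[\cite{OS81} for the disc, \cite{vHS90} for the annulus]\label{thm:homotopy}
Consider a flow in a piece, with weight $x_P$ on walk $P$. If $\sum_P x_P\cdot\mincr(P,\Gamma)\le q\cdot w(\Gamma)$ for every such curve $\Gamma$, then the demand of the flow can be routed with congestion $q$.
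\end{theorem}

The original statements concern edge-disjoint paths under a parity condition. To get the form above, round the capacities $qw_e$ up to positive rationals and the weights down to rationals, scale them to even integers, take parallel copies, and pass to the limit.

A subgraph $R$ of $A^*$ has \emph{stretch} $q$ if every walk $W$ between ports is homotopic to a walk in $R$ of length at most $q|W|$.

\begin{lemma}\label{lem:transfer}
If $A$ has perimeter $B$ and $R\subseteq A^*$ has stretch $q$, then $A$ has a $q$-good set of order at most $\cyc(R)+B$.
\end{lemma}
\begin{proof}
Let $F$ consist of the boundary edges and the edges crossed by $R$. Take a flow that respects the capacities on $F$. A curve $\Gamma$ traces a walk between ports of length $w(\Gamma)$. Since the faces are discs, $\Gamma$ is homotopic to a curve $\Gamma'$ that crosses only edges of $F$ and has $w(\Gamma')\le q\cdot w(\Gamma)$. The flow crosses $\Gamma'$ with total weight at most $w(\Gamma')$, so Theorem~\ref{thm:homotopy} applies.

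Let $F^*$ be the subgraph of the ordinary planar dual corresponding to $F$. The components of $A-F$ correspond to the $\cyc(F^*)+1$ faces of $F^*$, and $\cyc(F^*)\le\cyc(R)+B-1$.
\end{proof}

We also use two facts from \cite{Tho04}. First, a connected planar graph with edge lengths and node weights has three shortest paths whose removal leaves components of at most half the total weight. Second, in any graph, for each node $v$ and shortest path $Q$ there is a \emph{$\gamma$-cover of $v$ on $Q$}. This is a set of $O(1/\gamma)$ nodes of $Q$ such that, for every $x\in Q$, some $y$ in the set has $d(v,y)+d(y,x)\le(1+\gamma)d(v,x)$.

\subsection{Warm-up: the disc case}

In a disc, walks with the same ends are homotopic. So Lemma~\ref{lem:piece} for discs follows from Lemma~\ref{lem:transfer} and the next lemma, applied to $A^*$ and its ports.

\begin{lemma}\label{lem:sparse}
Let $R$ be a connected planar graph with positive lengths, and let $K$ be a set of $B\ge1$ nodes. There is a subgraph $R'$ with $\cyc(R')=O(B^{7/4}\gamma^{-3})$ in which distances between nodes of $K$ grow by a factor of at most $(1+\gamma)^2$. We may require $R'$ to contain two given disjoint shortest paths $Q_0,Q_1$.
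\end{lemma}
\begin{proof}
Lengthen the edges outside the forest $Q_0\cup Q_1$ by generic, arbitrarily small amounts. This is harmless, since $R$ has finitely many subgraphs. Shortest paths are now unique, so two of them meet in at most one subpath. Adding paths one at a time shows that
\begin{equation}\label{eq:cyc}
\text{a union of shortest paths has $\cyc$ at most the number of intersecting pairs.}
\end{equation}

\emph{Step 1. Reducing the number of pairs.} This step follows \cite{Tho04,CGH16}. Find three shortest paths whose removal halves $K$. On each of them take a $\gamma$-cover of every $t\in K$. List the pairs formed by $t$ and a node of one of its covers, and the pairs of consecutive cover nodes along each path. Delete the three paths and recurse on each component with at least two nodes of $K$. This lists $M=O(B\log(2B)/\gamma)$ pairs.

A shortest path between $t,t'\in K$ stays in the current subgraph until it meets one of the separating paths. The covers of $t$ and $t'$ on that path give a chain of listed pairs from $t$ to $t'$, of total distance at most $(1+\gamma)d(t,t')$.

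Let $\mathcal P$ be the set of shortest paths in $R$ between listed pairs. It suffices to preserve the distances of these pairs within $1+\gamma$ by a subgraph with $\cyc=O(M^{5/3}/\gamma)$. If $M<\gamma^{-3}$, the union of $\mathcal P$, $Q_0$ and $Q_1$ does this by \eqref{eq:cyc}. Assume $M\ge\gamma^{-3}$.

\emph{Step 2. Sampling.} Draw $p=\lceil\gamma M^{1/3}\rceil$ paths from $\mathcal P$ independently and uniformly. Call these paths, together with $Q_0$ and $Q_1$, the \emph{spines}. The \emph{tails} of $P\in\mathcal P$ are its maximal prefix and maximal suffix that avoid all spines. If $P$ meets a spine, its \emph{chord} is the subpath between its first and last nodes on spines. Thus $P$ consists of its tails, its chord, and at most two linking edges.

Order the members of $\mathcal P$ that meet $P$ by their first common node along $P$. If at least $i$ of them meet the prefix, then none of the first $i$ was drawn. So a tail meets at most $\sum_{i=1}^M(1-i/M)^p\le M/p$ members of $\mathcal P$ in expectation. Fix a sample for which the total over all tails is at most $2M^2/p$.

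\emph{Step 3. Discarding chords.} Ignore chords without edges. For every other chord fix a spine through its first node and a spine through its last node. This ordered pair is its \emph{class}. Process the chords by nondecreasing length. Keep a chord $C$, from $x$ to $y$, unless some already kept chord $C'$ of its class, from $x'$ to $y'$, satisfies
\[
d(x,x')+|C'|+d(y',y)\le(1+\gamma)|C|.
\]
Let $R'$ consist of the spines, tails, linking edges and kept chords. The two distances on the left are realized along spines, so $R'$ preserves each listed distance within $1+\gamma$.

Fix a kept chord $\sigma$ and a class. We claim that $O(\gamma^{-3})$ kept chords of this class meet $\sigma$ and are at least as long as $\sigma$. Let $C'$ and $C$ be two of them, kept in this order, and put $\Lambda=d(x,x')+d(y,y')$. Crossing between them along $\sigma$ bounds $\Lambda$ from above, and the fact that $C$ was kept bounds it from below:
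\[
\gamma|C|\le(1+\gamma)|C|-|C'|<\Lambda\le|C|+|C'|+2|\sigma|\le|C|+3|C'|.
\]
In particular $|C'|>\gamma|C|/4$, so the lengths lie in $O(\log(1/\gamma))$ ranges $[L,2L)$. Represent a chord by the positions of its ends along the two spines. Within one range, these points of the plane have pairwise $\ell_1$-distances in $(\gamma L,8L]$. There are $O(\gamma^{-2})$ such points, which proves the claim.

Now apply \eqref{eq:cyc} to the spines, tails and kept chords, and then add the at most $2M$ linking edges. There are $O(p^2)$ classes, so
\[
\cyc(R')=O(Mp+M^2/p+Mp^2\gamma^{-3})=O(M^{5/3}/\gamma).\qedhere
\]
\end{proof}

\subsection{The annulus case}

Let $A$ be a piece in an annulus, and let $K_1,K_2$ be the sets of ports at its two boundary circles. A closed walk of $A^*$ is \emph{essential} if it is not contractible. Let $C^*$ be a shortest essential cycle and put $\lambda=|C^*|$. By planar duality, the essential cycles are the minimal cuts between the two boundary circles. Hence $\lambda$ is the value of a maximum flow between the circles. A closed walk with winding number $j$ has length at least $|j|\lambda$, because it decomposes into cycles with winding numbers in $\{0,\pm1\}$.

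We call $A$ \emph{tame} if there are a shortest $K_1$--$K_2$ path $Q$ and a real number $\tau$ such that
\begin{equation}\label{eq:tame}
|W|\ge\gamma\cdot|d(K_1,u)-\tau|\qquad\text{for every $u\in Q$ and every essential closed walk $W$ through $u$.}
\end{equation}

\begin{claim}\label{clm:tame}
Lemma~\ref{lem:piece} holds for tame pieces.
\end{claim}
\begin{proof}
Extend $Q$ inside its two end faces to an arc between the boundary circles, and slice the annulus along this arc. This turns $A^*$ into a planar graph with two copies of $Q$. The lift of $A^*$ to the universal cover of the annulus is a chain of copies $R_i$ of this graph, $i\in\mathbb Z$, in which $Q_i=R_{i-1}\cap R_i$ is a copy of $Q$.

From now on distances are measured in the lift. Each $Q_i$ is a shortest path and separates the chain. So any two nodes of $R_i$ are joined by a shortest path inside $R_i$. The cycle $C^*$ meets $Q$ at some node $c$, and its copies $c_i\in Q_i$ satisfy $d(c_i,c_j)=|i-j|\lambda$.

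Call the copies of the ports and of $c$ \emph{marked}, and put $J=\lceil\gamma^{-2}\rceil$. For each marked $a\in R_0$ and each $1\le i\le2J$, take a $(\gamma/J)$-cover of $a$ on $Q_i$. The nodes of these covers and all their translates are the \emph{portals}. The graph $R_0$ contains $O(BJ^2/\gamma)=O(B\gamma^{-5})$ marked nodes and portals.

Apply Lemma~\ref{lem:sparse} to $R_0$, these nodes, and the paths $Q_0,Q_1$. Let $R\subseteq A^*$ be the projection of the resulting subgraph. Identifying $Q_0$ with $Q_1$ raises $\cyc$ by at most one, so $\cyc(R)=O(B^{7/4}\gamma^{-12})$. Let $d'$ be the distance in the lift of $R$. Walks with the same lifted ends are homotopic. By Lemma~\ref{lem:transfer} and symmetry, it therefore suffices to prove $d'(a,b)\le(1+O(\gamma))d(a,b)$ for marked $a\in R_0$ and $b\in R_j$ with $j\ge0$.

\emph{Case 1: $j\le2J$.} Allowing $b$ to be a portal too, we show by induction on $j$ that
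\[
d'(a,b)\le(1+\gamma)^2(1+\gamma/J)^j\,d(a,b).
\]
For $j=0$ this is Lemma~\ref{lem:sparse}. For $j\ge1$, a shortest $a$--$b$ path meets $Q_j$. So some portal $y\in Q_j$ has $d(a,y)+d(y,b)\le(1+\gamma/J)d(a,b)$. Apply the induction hypothesis to $y\in R_{j-1}$, and the guarantee of Lemma~\ref{lem:sparse} to $y,b\in R_j$.

\emph{Case 2: $j>2J$.} Let $W$ be a shortest $a$--$b$ path. For $1\le i\le j$ let $u_i$ be its first node on $Q_i$, and for $i<j$ put $\ell_i=d(u_i,u_{i+1})$. Project the part of $W$ from $u_i$ to $u_{i+1}$ and close it along $Q$. Since $Q$ is shortest, this gives an essential closed walk of length at most $2\ell_i$. Hence $\lambda\le2\ell_i$. Applying \eqref{eq:tame} to this walk and to $C^*$ gives
\[
d(u_i,c_i)\le(2\ell_i+\lambda)/\gamma\le4\ell_i/\gamma.
\]
Choose $i\in[1,J]$ and $i'\in[j-J,j-1]$ with $\ell_i,\ell_{i'}\le|W|/J\le\gamma^2|W|$. Then
\[
d(a,c_i)+(i'-i)\lambda+d(c_{i'},b)\le(1+16\gamma)|W|.
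\]
After a translation, Case 1 applies to each consecutive pair in $a,c_i,c_{i+1},\dots,c_{i'},b$. Summing these bounds finishes the proof.
\end{proof}

We now treat an arbitrary piece in an annulus. For $i=1,2$ define
\[
\rho_i=\min\{\,d(K_i,W)+|W|/\gamma \;:\; W\text{ an essential closed walk}\,\}.
\]
The minimum is attained by a cycle $C_i$, since $W$ contains an essential cycle $C$ with $d(K_i,C)\le d(K_i,W)+|W|-|C|$.

Suppose first that $d(K_1,K_2)\le\rho_1+\rho_2$. Let $u$ lie on a shortest $K_1$--$K_2$ path. An essential closed walk through $u$ has length at least $\gamma(\rho_1-d(K_1,u))$. It also has length at least $\gamma(\rho_2-d(K_2,u))\ge\gamma(d(K_1,u)-\rho_1)$. So $A$ is tame with $\tau=\rho_1$, and we are done. From now on assume $d(K_1,K_2)>\rho_1+\rho_2$.

\paragraph{Level cycles.}
Write $\psi_i=d(K_i,\cdot)$. This function varies by at most $\lambda/2$ on $C^*$. We can therefore choose $t_i\in\{\rho_i-\lambda,\rho_i\}$ so that $C^*$ lies entirely in $\{\psi_i\le t_i\}$ or entirely in $\{\psi_i>t_i\}$. Put $I_i=[d(K_i,C_i)+|C_i|,\,t_i]$. Since $\lambda\le|C_i|$ and $\gamma\le1/4$, this interval has length at least $|C_i|/(2\gamma)$.

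Let $o_1,o_2$ be the nodes for the two boundary circles in the ordinary planar dual. For $t\in I_i$, the set $N_i(t)=\{o_i\}\cup\{\psi_i\le t\}$ is connected in this dual. Delete it, and let $O_i(t)$ be the component containing $o_{3-i}$. Both $O_i(t)$ and its complement are connected, so the edges between them correspond to a cycle $Z_i(t)$ of $A$. Let $\Delta_i(t)$ be the open side of $Z_i(t)$ that contains $o_i$. These cycles have three properties.
\begin{enumerate}
\item[(a)] The dual of each edge of $Z_i(t)$ joins a node with $\psi_i\le t$ to a node with $\psi_i>t$. No boundary edge occurs, because $K_i\subseteq N_i(t)$ and $K_{3-i}\subseteq O_i(t)$. So for uniform $t\in I_i$ we have $\Pr[e\in Z_i(t)]\le2\gamma w_e/|C_i|$. Also, $Z_i(t_i)$ uses no edge of the cut $C^*$.
\item[(b)] The region $\Delta_i(t)$ grows with $t$ and contains the curve $C_i$. So the cut $C_i$ separates boundary circle $i$ from $Z_i(t)$.
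\item[(c)] The regions $\Delta_1(t_1)$ and $\Delta_2(t_2)$ are disjoint. Indeed, $N_1(t_1)$ and $N_2(t_2)$ are disjoint, so $N_2(t_2)\subseteq O_1(t_1)$. The complement of $O_1(t_1)$ is connected, contains $o_1$ and avoids $N_2(t_2)$, so it lies in $O_2(t_2)$.
\end{enumerate}

\begin{claim}\label{clm:long}
The set $F_0$ of all edges outside $Z_1(t_1)\cup Z_2(t_2)$ is $(1+4\gamma)$-good.
\end{claim}
\begin{proof}
Take a flow that respects the capacities on $F_0$. By (a), at most $\lambda$ units travel between the two boundary circles. Pick $s_i\in I_i$ uniformly, and write $Z_i=Z_i(s_i)$ and $\Delta_i=\Delta_i(s_i)$.

Leave unchanged every walk that has no vertex on $Z_1\cup Z_2$. Of every other walk retain two segments, one up to its first vertex on $Z_1\cup Z_2$ and one from its last such vertex. Everything retained uses only edges inside $\Delta_1\cup\Delta_2$. These edges belong to $F_0$ by (b) and (c), so their capacities are respected. The segments from circle $i$ end on $Z_i$, and by (b) their total weight is at most $|C_i|$.

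Now take a feasible flow of value $\lambda$ between the boundary circles. Each of its paths has a subpath from $Z_1$ to $Z_2$, possibly trivial, that avoids $\Delta_1\cup\Delta_2$. Use these subpaths, fractionally, to carry the walks whose ends lie on different circles. No capacity is exceeded so far.

Finally, reconnect all walks by paths along $Z_1$ and $Z_2$. This adds load at most $|C_i|$ to each edge of $Z_i$. By (a), averaging over $s_1$ and $s_2$ gives an added load of at most $4\gamma w_e$ on every edge $e$.
\end{proof}

Contract $Z_i(t_i)$ to a vertex $z_i$, for $i=1,2$. The result is glued at $z_1,z_2$ from three graphs: the parts $A_1,A_2$ drawn in $\Delta_1(t_1),\Delta_2(t_2)$, and the connected remainder $A_0$ with terminals $z_1,z_2$. In $A_0$, a minimum $z_1$--$z_2$ cut is a $1$-good set of order $2$. If $z_1=z_2$ we take the empty set instead.

To make $A_i$ a piece, choose one of its faces that was incident to an edge of $Z_i(t_i)$. Draw in this face a loop of capacity $0$ at $z_i$, and let the loop be the second boundary circle. The dual of $A_i$ is the part of $A^*$ inside $\Delta_i(t_i)$, with the same notion of essential walk. By (a), the new port has $\psi_i\le t_i\le\rho_i$. A shortest path to it from $K_i$ stays in $\Delta_i(t_i)$. The definition of $\rho_i$ now shows that $A_i$ is tame with $\tau=\rho_i$. Claims~\ref{clm:tame} and~\ref{clm:long} and Observation~\ref{obs:glue} complete the proof of Lemma~\ref{lem:piece}.

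\subsection{Completing the proof of Theorem~\ref{thm:planar}}

For a graph $Y$ drawn on a surface $\Sigma$, a \emph{face} is a component of $\Sigma\setminus Y$. Its \emph{perimeter} is the number of edge sides incident to it. The next lemma is proved in Appendix~\ref{apx:division}.

\begin{lemma}\label{lem:division}
Consider an $n$-vertex triangulation of a closed surface of Euler genus at most $g$, with $k\ge2$ terminals. If $\theta=n/(k+g)$ exceeds a sufficiently large constant, then there is a subgraph $Y$ whose faces are open discs and open annuli containing no terminals, and whose face perimeters $B_1,B_2,\dots$ satisfy $\sum_jB_j^{7/4}=O(n\theta^{-1/16})$.
\end{lemma}

\begin{lemma}\label{lem:halve}
Let $G$ be a connected $n$-vertex graph of Euler genus at most $g$ with $k$ terminals. If $\theta=n/(k+g)$ exceeds a sufficiently large constant, then $G$ has a $(1+O(\theta^{-1/200}))$-good set of order at most $n/2$.
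\end{lemma}
\begin{proof}
Delete loops and merge parallel edges. Embed $G$ cellularly in a surface of Euler genus at most $g$. Triangulate it with auxiliary edges, and apply Lemma~\ref{lem:division}.

Cutting along $Y$ turns each face into a closed disc or annulus. Give its boundary edges capacity $0$ and delete the auxiliary edges in its interior. Since $G$ is connected, each component of what remains contains a boundary circle. So each face gives one piece, or two components that are each a piece in a disc.

The graph $G$ is glued from these pieces and one further graph, formed by the edges of $G$ in $Y$. In that graph we make every vertex a terminal and keep every edge. Apply Lemma~\ref{lem:piece} to the pieces with $\gamma=\theta^{-1/200}$. By Observation~\ref{obs:glue} we obtain a $(1+O(\gamma))$-good set of order
\[
O(n\theta^{-1/16}\gamma^{-12})=O(n\theta^{-1/400})\le n/2.\qedhere
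\]
\end{proof}

Let $\theta_0=(C_0/\eps)^{200}$ for a large constant $C_0$. While the graph has more than $\theta_0(k+g)$ vertices, apply Lemma~\ref{lem:halve} and contract all edges outside the good set. Contraction does not increase the genus, and $\theta$ at least halves in each round. The final quality is therefore at most
\[
\prod_{j\ge0}\Big(1+O\big((2^j\theta_0)^{-1/200}\big)\Big)\le\exp\big(O(\eps/C_0)\big)\le1+\eps.
\]
This proves Theorem~\ref{thm:planar}.

\section{Proof of Theorem~\ref{thm:minor}}\label{sec:minor}

Fix a connected $K_h$-minor-free graph $G=(V,E,w)$. For capacities $u\in\mathbb R_{\ge0}^E$ and sets $K,A\subseteq V$, define
\[
f_{u,K}(A)=\min\{u(\delta(X)) : X\cap K=A\cap K\}.
\]
This is a symmetric submodular function of $A$. Our task is to approximate $f=f_{w,T}$. We use the exact sparsifiers of size $2^{2^k}$ from \cite{HKNR98}, and the following two theorems.

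\begin{theorem}[\cite{KPR93}; see also \cite{Rab08}]\label{thm:kpr}
Let $K$ be a set of vertices in a $K_h$-minor-free graph with capacities $c$. Suppose $c(\delta(X))\ge\gamma|X\cap K|/|K|$ whenever $|X\cap K|\le|K|/2$. Then $1/|K|^2$ units can be routed simultaneously between all ordered pairs of $K$ with congestion $O_h(1/\gamma)$.
\end{theorem}

\begin{theorem}[\cite{JLLS23}]\label{thm:jlls}
Let $f_1,\dots,f_m$ be symmetric submodular functions on $n\ge2$ elements with $f_i(\emptyset)=0$. There are weights $\alpha_i\ge0$, of which at most $n\cdot\poly(\log n/\eps)$ are nonzero, such that $\sum_if_i\le\sum_i\alpha_if_i\le(1+\eps)\sum_if_i$.
\end{theorem}

\subsection{Balanced cuts with few portals}

Given edge lengths $\ell$, write $\langle u,\ell\rangle=\sum_eu_e\ell_e$. Let $d(e,Z)$ be the distance to $Z$ from the nearer end of the edge $e$.

\begin{lemma}\label{lem:separator}
Let $u\ge0$ be capacities and $\ell>0$ be lengths on $E$. Let $K\subseteq V$ with $|K|\ge2$, and let $0<\gamma<1$. There are a nonempty set $Z$ of $O_h(\gamma^{-2})$ vertices and a partition $(V_1,V_2)$ of $V$ such that $|K\cap V_i|\le\frac34|K|$ for $i=1,2$, and
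\[
\sum_{e\in\delta(V_1)}u_e\,d(e,Z)\le\gamma\langle u,\ell\rangle.
\]
\end{lemma}
\begin{proof}
The case $u=0$ is trivial, so scale $u$ to make $\langle u,\ell\rangle=1$. Give each vertex $v$ the mass $\sum_{e\ni v}u_e\ell_e$, plus $1/|K|$ if $v\in K$. The total mass is at most $3$. Put $\beta=\beta_h\gamma^2$, where $\beta_h>0$ is a small constant chosen below.

Let $r(v)$ be the least radius for which the closed ball $\ball(v,r(v))$ has mass at least $\beta$. Scan the vertices by nondecreasing $r(v)$, and add $v$ to $Z$ if its ball is disjoint from the balls already chosen. Then $|Z|\le3/\beta$, and $\rho(v):=d(v,Z)\le2r(v)$ for all $v$. Consequently,
\begin{equation}\label{eq:ball}
\ball(v,\rho(v)/3)\text{ has mass less than }\beta\qquad\text{for every }v\notin Z.
\end{equation}

Put $c_e=u_e\,d(e,Z)$. Start with $U=V$, and write $K'=K\cap U$. While $|K'|>\frac34|K|$, look for a set $X\subseteq U$ with $|X\cap K'|\le|K'|/2$ whose boundary in $G[U]$ has $c$-capacity less than $\frac\gamma2|X\cap K'|/|K'|$, and remove $X$ from $U$. If such a set is always found, the final partition $(U,V\setminus U)$ is as required. Indeed, at most $(\frac14+\frac12)|K|$ vertices of $K$ are removed, and the total cost is at most $\frac\gamma2\cdot\frac43\le\gamma$.

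Suppose that at some point there is no such set. We will find a $K_h$ minor. By Theorem~\ref{thm:kpr} there is a random path $P$, with independent uniform ends in $K'$, such that $\Pr[e\in P]=O_h(c_e/\gamma)$ for every $e$. Edges at $Z$ have $c_e=0$, and $|K'|\ge2$. Hence $K'$ and $P$ both avoid $Z$.

For $v\notin Z$ put $N(v)=\ball(v,\rho(v)/6)$. We first bound the probability that $P$ meets $N(v)$. Averaging over $t\in[\rho(v)/6,\rho(v)/3]$ and using \eqref{eq:ball}, we find a ball $X=\ball(v,t)$ with $u(\delta(X))\le6\beta/\rho(v)$. The edges of $\delta(X)$ have $d(e,Z)\le\frac43\rho(v)$, so $c(\delta(X))\le8\beta$. To meet $N(v)$, the path must start in $X$ or use an edge of $\delta(X)$. Therefore
\[
\Pr[P\text{ meets }N(v)]\le\tfrac43\beta+O_h(\beta/\gamma)=O_h(\beta/\gamma).
\]

Next we cover $P$ by such sets. Let $v_0$ be its first vertex, and let $v_{j+1}$ be the first vertex after $v_j$ that lies outside $N(v_j)$. The edges from $v_j$ to $v_{j+1}$ have total length more than $\rho(v_j)/6$, and each has $d(e,Z)\le\frac76\rho(v_j)$. They contribute at least $1/7$ to $\sum_{e\in P}\ell_e/d(e,Z)$. The expectation of this sum is $O_h(\langle u,\ell\rangle/\gamma)=O_h(1/\gamma)$. So $P$ is covered by $O_h(1/\gamma)$ sets $N(v_j)$ in expectation. It follows that two independent copies of $P$ meet with probability $O_h(\beta/\gamma^2)=O_h(\beta_h)$.

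We finish as in \cite{KL24}. Subdivide every edge of $K_h$ twice. Map the vertices of this graph to independent uniform vertices of $K'$. Map each edge to a path distributed as $P$ conditioned on the chosen ends. Edges with no common endpoint receive independent paths. If $\beta_h$ is small enough, a union bound gives an outcome in which all such pairs of paths are disjoint.

For each original vertex $i$ of $K_h$, let $S_i$ be the union of the paths of the edges at $i$. The sets $S_i$ are connected and disjoint. The path of the middle edge between $i$ and $j$ meets $S_i$ and $S_j$. It avoids every other $S_l$ and every other middle path. This gives a $K_h$ minor, a contradiction.
\end{proof}

\subsection{Random decompositions and a near-quadratic bound}

A \emph{scheme} $\pi$ is a finite list of pairs $(w_i,T_i)$, with $w_i\in\mathbb R^E_{\ge0}$ and $\emptyset\ne T_i\subseteq V$, such that
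\begin{itemize}
\item the set $Z_\pi=\bigcup_iT_i$ contains $T$, and $\sum_i|T_i|\le2k$;
\item the vector $w_\pi=\sum_iw_i$ satisfies $w_\pi\ge w$; and
\item $f(A)\le\sum_if_{w_i,T_i}(A)$ for every $A\subseteq V$.
\end{itemize}
Its \emph{width} is $\max_i|T_i|$. We view $(w_i,T_i)$ as a copy of $G$ with capacities $w_i$ and terminals $T_i$.

\begin{lemma}\label{lem:scheme}
For every $0<\eta<1$ there is a finitely supported distribution on schemes of width $O_h(\eta^{-3})$ with $\E[w_\pi]\le(1+2\eta)w$.
\end{lemma}
\begin{proof}
Put $b=C_h\eta^{-3}$ for a large constant $C_h$. We first fix lengths $\ell>0$ and find one scheme of width at most $b$ with $\langle w_\pi,\ell\rangle\le(1+\eta)\langle w,\ell\rangle$.

Start with the pair $(w,T)$. While some pair $(u,K)$ has $|K|>b$, apply Lemma~\ref{lem:separator} to it with $\gamma=|K|^{-1/3}$. For $e\in\delta(V_1)$, let $P_e$ be a shortest path to $Z$ from the nearer end of $e$, and assign $e$ to the side containing its other end. Assign every other edge to the side containing it. Put $y=\sum_{e\in\delta(V_1)}u_e\mathbf 1_{P_e}$, so that $\langle y,\ell\rangle\le\gamma\langle u,\ell\rangle$. Replace $(u,K)$ by the two pairs
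\[
u_i=y+(u\text{ restricted to the edges assigned to side }i),\qquad K_i=(K\cap V_i)\cup Z.
\]
Then $u_1+u_2=u+2y\ge u$ and $K\subseteq K_1\cup K_2$.

We check that $f_{u,K}(A)\le f_{u_1,K_1}(A)+f_{u_2,K_2}(A)$. Let $X_1,X_2$ attain the two minima on the right. They agree on $Z$. The set $X=(X_1\cap V_1)\cup(X_2\cap V_2)$ agrees with $A$ on $K$. Consider an edge $e\in\delta(X)$, assigned to side $i$. If $e\in\delta(X_i)$, the restriction of $u$ in $u_i$ pays for it. Otherwise $e\in\delta(V_1)$, and $X_1,X_2$ disagree at the start of $P_e$. They agree at its end, so one of them cuts $P_e$, and the term $u_e\mathbf 1_{P_e}$ of $y$ pays for $e$. This proves the inequality.

For large $C_h$ we have $|K_i|\le\frac34|K|+O_h(|K|^{2/3})\le\frac45|K|$, so the process ends. A split multiplies both $\langle u,\ell\rangle$ and $|K|$, summed over the two children, by at most $1+O_h(|K|^{-1/3})$. Along any branch of the recursion the sizes decrease geometrically, so the product of these factors is at most $\exp(O_h(b^{-1/3}))\le1+\eta$. The final list is the desired scheme.

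Now suppose the lemma fails. Then the convex hull of the vectors $w_\pi$, over schemes of width at most $b$, misses the open convex set $\{x:x<(1+2\eta)w\}$. A separating hyperplane gives a nonzero $\ell\ge0$ with $\langle w_\pi,\ell\rangle\ge(1+2\eta)\langle w,\ell\rangle>0$ for all such $\pi$. Applying the first part to a slightly larger, strictly positive length vector gives a contradiction.
\end{proof}

\begin{lemma}\label{lem:quadratic}
Every $K_h$-minor-free graph with $k$ terminals has a quality-$(1+\eps)$ cut sparsifier on $k^2(\log k)^{O(1)}\cdot2^{2^{O_h(1/\eps^3)}}$ vertices.
\end{lemma}
\begin{proof}
Use Lemma~\ref{lem:scheme} with $\eta=\eps$. Form $G_\pi$ from the copies $(w_i,T_i)$ by identifying terminals that come from the same vertex of $G$. Let $f_\pi(S)=\mc_{G_\pi}(S,T\setminus S)$. The definition of a scheme gives $f_\pi\ge f$. If $X$ attains $f(S)$, using $X$ in every copy gives $f_\pi(S)\le w_\pi(\delta(X))$. Hence $f\le\E[f_\pi]\le(1+2\eps)f$.

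By Theorem~\ref{thm:jlls}, we can keep $k\cdot\poly(\log k/\eps)$ of the graphs $G_\pi$, rescale them, and glue them at $T$. Each consists of at most $2k$ copies with $O_h(\eps^{-3})$ terminals each. Replace every copy by an exact cut sparsifier \cite{HKNR98}. The quality is $1+O(\eps)$, and we rescale $\eps$.
\end{proof}

\subsection{Construction of the near-linear sparsifier}

Put $\eta=\eps/\log^2(k/\eps)$ and $D=\lceil\log(k/\eta)\rceil$, so that $\eta D^2=O(\eps)$. Let $\pi$ be the random scheme of Lemma~\ref{lem:scheme}. Give each vertex the weight $p(v)=\min\{\eta,\Pr[v\in Z_\pi]\}$, and call $v$ \emph{heavy} if $p(v)=\eta$. All terminals are heavy, and $p(V)\le2k$.

\subsubsection*{Step 1. Choosing the hubs}

We build a hierarchy of clusters, starting from $V$. A cluster $U$ with $p(U)\le2\eta$ is a \emph{leaf}. Otherwise, consider all partitions of $U$ into any number of parts, each of weight at most $p(U)/2$. The partition into singletons is one of them. Choose one that minimizes the capacity $w(Q_U)$ of the set $Q_U$ of edges between different parts, and make its parts the children of $U$.

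Each leaf has at most $D$ proper ancestors and at most two heavy vertices. The \emph{hubs} are the heavy vertices together with one new node for each non-leaf cluster. There are at most $(D+2)k/\eta$ hubs.

\subsubsection*{Step 2. Mapping vertices to hubs}

For a leaf $L$, form a graph $G_L$ from $G[L]$ by adding the hubs of its proper ancestors. Each edge $vv'$ with $v\in L$ and $v'\notin L$ belongs to $Q_U$ for exactly one ancestor $U$. Represent it in $G_L$ by an edge of the same capacity from $v$ to the hub of $U$.

The graph $G_L$ contains at most $D+2$ hubs. Take a Gomory--Hu tree of $G_L$ on these hubs \cite{GH61}. This is a tree on the hubs together with a map $\phi$ from $V(G_L)$ to the hubs that fixes each hub. For every tree edge $st$, the preimages of the two sides of the tree form a minimum $s$--$t$ cut of $G_L$. Doing this for all leaves defines $\phi$ on $V$.

\subsubsection*{Step 3. Gluing the schemes}

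For every scheme $\pi$ in the support and every pair $(w_i,T_i)$ of $\pi$, take a copy of $G$ with capacities $\Pr[\pi]\cdot w_i$. In this copy, identify each $z\in T_i$ with the hub $\phi(z)$. Call the resulting graph $H$. Its terminals are the hubs $t\in T$.

\begin{claim}\label{clm:merge}
For every $S\subseteq T$, we have $f(S)\le\mc_H(S,T\setminus S)\le(1+O(\eta D^2))f(S)$.
\end{claim}
\begin{proof}
Fix the set of hubs on the side of $S$, and let $A\subseteq V$ be its preimage under $\phi$. Then $A\cap T=S$. The cheapest cut of $H$ with this choice of hubs has value $\E[\sum_if_{w_i,T_i}(A)]\ge f(S)$. This proves the first inequality.

For the second, let $x:V\to\{0,1\}$ be the coloring given by a set $X$ that attains $f(S)$. Extend $x$ to the hub of each non-leaf cluster $U$, using a color that carries at least half of $p(U)$. Let $U'$ be the set of vertices of $U$ with the other color. Removing $U'$ from the children of $U$ and making it a separate part gives another admissible partition. By minimality, the edges of $Q_U$ with an end in $U'$ have total capacity at most $w(\delta(X)\cap E(G[U]))$. Summing over all non-leaf clusters gives at most $Df(S)$. So the edges cut by $x$ in all the graphs $G_L$ have total capacity at most $(2D+1)f(S)$.

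Let $x'=x\circ\phi$. An edge of $G_L$ cut by $x'$ lies in the minimum cut of some Gomory--Hu tree edge whose ends have different colors. There are at most $D+1$ such tree edges, and each of their cuts costs no more than the cut of $G_L$ given by $x$.

Call an edge of $G$ \emph{bad} if one of its representatives in the graphs $G_L$ is cut by $x$ or by $x'$. We have shown that the set $F$ of bad edges satisfies
\[
w(F)\le(D+2)(2D+1)f(S).
\]

Call a leaf \emph{active} for $\pi$ if it contains a non-heavy vertex of $Z_\pi$. A leaf $L$ is active with probability at most $p(L)\le2\eta$. Color the active leaves by $x'$ and the other leaves by $x$, and let $F_\pi$ be the set of edges cut by this coloring. The coloring agrees with $x\circ\phi$ on $Z_\pi$. So we may color the hubs of $H$ by $x$ and use this coloring in every copy that belongs to $\pi$. The resulting cut of $H$ has value $\E[w_\pi(F_\pi)]$.

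We have $F_\pi\subseteq F$. For edges inside a leaf this is immediate. If an edge of $Q_U$ is not bad, then both its ends have the color of the hub of $U$ under both $x$ and $x'$, so it is not in $F_\pi$. Moreover, an edge of $F_\pi\setminus\delta(X)$ has an end in an active leaf, which happens with probability at most $4\eta$. Since $w_\pi\ge w$,
\[
\E[w_\pi(F_\pi)]\le\E[w(F_\pi)]+\E[(w_\pi-w)(F)]\le f(S)+6\eta\,w(F).\qedhere
\]
\end{proof}

\subsubsection*{Step 4. Compressing the copies}

Each copy in $H$ defines a symmetric submodular function on the hubs, namely its minimum cut for a given bipartition of the hubs. By Theorem~\ref{thm:jlls}, we may keep and rescale $k\cdot\poly(\log k/\eps)$ copies and discard the rest, losing a factor $1+\eps$.

Before its terminals are identified with hubs, each kept copy is a $K_h$-minor-free graph with $O_h(\eta^{-3})=O_h(\poly(\log k/\eps))$ terminals. Replace it by the sparsifier of Lemma~\ref{lem:quadratic}, and then make the same identifications. This loses another factor $1+\eps$. The final graph has
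\[
k\cdot(\log k)^{O(1)}\cdot2^{2^{O_h(1/\eps^3)}}
\]
vertices, and by Claim~\ref{clm:merge} its quality is $1+O(\eps)$. Rescaling $\eps$ proves Theorem~\ref{thm:minor}.

\appendix
\section{Missing Proofs}

\subsection{Proof of Lemma~\ref{lem:division}}\label{apx:division}

We use two standard results. An $N$-node graph of Euler genus $g$ becomes planar after deleting $O(\sqrt{gN})$ nodes \cite{Epp03}. The edges of an $N$-node planar graph with $m$ marked nodes can be partitioned into $O(N/r)$ regions, each with $O(r)$ nodes, $O(\sqrt r)$ nodes shared with other regions, and $O(1+mr/N)$ marked nodes (\cite{Fre87}; \cite[Lemma 5.5]{CKT22}).

\paragraph{An initial division.}
Let $\Sigma$ be the surface and put $r=\lfloor\sqrt\theta\rfloor$. The dual of the triangulation has $\Theta(n)$ nodes, all of degree $3$. Delete the dual edges at a planarizing set and mark their ends. Divide the remaining planar graph into regions as above. Each region has $O(1)$ marked nodes.

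Let $Y_0$ be the subgraph formed by the edges whose duals touch a shared or marked node. It has $O(n/\sqrt r)$ edges. A face of $Y_0$ is a single triangle or consists of triangles of one region. So it has $O(r)$ triangles and perimeter $O(\sqrt r)$.

\paragraph{Filling discs.}
Take disjoint thin regular neighborhoods of the components of $Y_0$, and consider their boundary circles. Call a closed disc in $\Sigma$ \emph{empty} if it contains no terminal and is bounded by one of these circles. Two empty discs are nested or disjoint, since they cannot cover $\Sigma$. Obtain $Y_1$ from $Y_0$ by deleting all components that lie in empty discs.

Each face $P$ of $Y_1$ is the union of one face $P_0$ of $Y_0$ and the maximal empty discs whose boundaries lie in $P_0$. The perimeter of $P$ is at most that of $P_0$.

Call $P$ \emph{exceptional} unless it is an open disc or open annulus without terminals. We claim that $O(k+g)$ faces are exceptional. Cut $\Sigma$ along the circles around the components of $Y_1$. The parts are the neighborhoods of these components and slightly shrunken copies of the faces. Glue each face that is a disc without terminals back to its adjacent neighborhood. Now no part is a disc without terminals, since such a part would be an empty disc containing a component of $Y_1$.

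Puncture the parts at the terminals. Since $k\ge2$, every part then has Euler characteristic at most $0$. The characteristics sum to at least $2-g-k$, so at most $k+g$ of them are negative. An exceptional face of characteristic $0$ is a disc with one terminal, a M\"obius band, or all of $\Sigma$. There are at most $k$, $g$ and $1$ of these, respectively. This proves the claim.

\paragraph{Splitting the exceptional faces.}
Obtain $Y$ from $Y_1$ by adding, for each exceptional face $P$, all edges of the triangles of $P_0$. Empty discs contain no terminals, so every terminal now lies on $Y$.

A face of $Y$ inside $P$ is a triangle, or a component of $\Delta\setminus\overline{P_0}$ for a maximal empty disc $\Delta\subseteq P$. The set $\Delta\cap\overline{P_0}$ is connected and contains the boundary of $\Delta$, so each such component is an open disc. The faces of $Y$ inside $P$ have total perimeter $O(r)$.

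The other faces have perimeter $O(\sqrt r)$ each and $O(n/\sqrt r)$ in total. Hence
\[
\sum_jB_j^{7/4}=O\Big(\frac n{\sqrt r}\cdot r^{3/8}+(k+g)\,r^{7/4}\Big)=O(nr^{-1/8})=O(n\theta^{-1/16}).
\]
This proves the lemma.\qed

\end{document}
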